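\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\pr}{pr}
\newcommand{\G}{\mathbf G}\newcommand{\Gt}{\widetilde{\mathbf G}}
\newcommand{\bB}{\mathbf B}\newcommand{\bU}{\mathbf U}\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}\newcommand{\bN}{\mathbf N}\newcommand{\bc}{\mathbf c}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
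\newcommand{\cS}{\mathcal S}\newcommand{\cI}{\mathcal I}\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}\newcommand{\fB}{\mathfrak B}
\newcommand{\F}{\mathbb F}\newcommand{\C}{\mathbb C}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}\newcommand{\pH}{{}^{p}\!H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\title{Bessel sheaves and a canonical classification of the representations of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider a reductive group $\G$ over a finite field of odd good characteristic.
To each family of irreducible characters we attach a groupoid whose morphisms
are simple perverse sheaves on $\G$. The Bessel function of an irreducible
representation, formed with the generalized Gelfand--Graev models on its wave
front set, expands uniquely in the trace functions of these sheaves. The
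coefficients form an irreducible twisted representation of the rational
groupoid, and each such representation arises exactly once. This classifies
the irreducible representations in all Lusztig series, for arbitrary centre
and also for disconnected groups, without a pinning or a normalization.
The proof deduces from Lusztig's mass formula that the sheaves form a single
orbit under two copies of a component group, and then shows that Whittaker
averaging is exact on them.
\end{abstract}
\begingroup\small\tableofcontents\endgroup

\section{Introduction}

Throughout, $\G$ is a connected reductive group defined over $\F_q$, its
Frobenius endomorphism is $F$, and $G=\G^F$. The characteristic $p$ is odd and
good for $\G$, and $\psi$ is a fixed nontrivial character of $\F_p$.

A Whittaker datum $d$ for a unipotent class $\cO$ provides a connected
unipotent subgroup $\bU_d$ and a homomorphism $\bU_d\to\mathbb G_a$
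(Section~\ref{sec:data}). It also provides a copy $A_d$ of the component group
of the centralizer of an element of $\cO$. If $d$ is $F$-stable, we obtain a
character $\psi_d$ of $\bU_d^F$, and inducing it to $G$ gives Kawanaka's
generalized Gelfand--Graev character $\Gamma_d$. We write
$\overline\Gamma_\cO$ for the weighted average \eqref{eq:average} of these
characters. For a representation $\rho$ of $G$, let $\pi_d$ be the projector
onto its $\psi_d$-eigenspace $W_d(\rho)$. The \emph{Bessel functions} of
$\rho$ are
\[
 J^\rho_{d,d'}(g)=\pi_d\,\rho(g)\colon W_{d'}(\rho)\longrightarrow W_d(\rho)
 \qquad(g\in G).
\]
The set $\Irr(G)$ is partitioned into families $\cF_\bc$, indexed by the
$F$-stable two-sided cells $\bc$. Each family lies in a geometric Lusztig
series, and its members share a wave front set $\cO_\bc$. We determine the
structure of the Bessel functions for the data belonging to $\cO_\bc$, and we
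recover from it the individual members of the family.

\begin{theorem}[Classification by Bessel sheaves]\label{thm:main}
To every cell $\bc$ there is canonically attached a connected groupoid $\fB$.
Its set of objects is a disjoint union of finite sets $Y_d$, where $d$ runs
over the Whittaker data for $\cO_\bc$. The morphisms from $Y_{d'}$ to $Y_d$
form a finite set $\cS(d,d')$ of simple perverse sheaves on $\G$. The group
$A_d$ acts transitively on $Y_d$, and the automorphism group $\bar A_y$ of
$y\in Y_d$ is a quotient of the stabilizer of $y$ in $A_d$.

Suppose that $\bc$ is $F$-stable. Let $\fB^F$ be the groupoid of $F$-stable
objects and morphisms, and for each such morphism $b$ let $\chi_b$ be a
trace function of $b$. There is a $2$-cocycle $\kappa$ on $\fB^F$ with the
following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\rho\in\cF_\bc$ and $F$-stable $d,d'$ there are unique operators
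$\rho_b$ such that
\[
 J^\rho_{d,d'}(g)=\sum_{b\in\cS(d,d')^F}\chi_b(g)\,\rho_b\qquad(g\in G).
\]
They satisfy $\rho_b\rho_{b'}=\kappa(b,b')\rho_{bb'}$ when $b,b'$ are
composable, and $\rho_b\rho_{b'}=0$ otherwise.
\item The assignment $\rho\mapsto(\rho_b)$ is a bijection from $\cF_\bc$ to the
irreducible $\kappa$-twisted representations of $\fB^F$. Thus
\[
 \cF_\bc\xrightarrow{\ \sim\ }\coprod_{y}\Irr_\kappa(\bar A_y^F),
\]
where $y$ runs over the isomorphism classes of objects of $\fB^F$. For any
$F$-stable $y_0$, these classes are indexed by $H^1(F,\bar A_{y_0})$.
\item If $\rho$ corresponds to $(y,\sigma)$, then
\[
 \ip{\Gamma_d}{\rho}=\dim\sigma\cdot
 \#\{y'\in Y_d^F: y'\simeq y\text{ in }\fB^F\},\qquad
 \ip{\overline\Gamma_{\cO_\bc}}{\rho}=\frac{\dim\sigma}{|\bar A_y^F|},
\]
\[
 \frac{\Tr\rho(g)}{\dim\rho}=\frac1{|G|\dim\sigma}
 \sum_{h\in G}\ \sum_{b\in\bar A_y^F}\Tr\sigma(b)\,\chi_b(hgh^{-1}).
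\]
\item The bijections are equivariant for every composite of algebraic
automorphisms and Frobenius endomorphisms of $\G$ that commutes with $F$.
\end{enumerate}
\end{theorem}

Rescaling the $\chi_b$ rescales the $\rho_b$ and changes $\kappa$ by a
coboundary. It leaves the twisted groupoid algebra and its modules unchanged.
There is no hypothesis on $q$, on the centre or on the Lusztig series.
Theorem~\ref{thm:disconnected} extends the classification to disconnected
reductive groups, where $\kappa$ carries the Clifford-theoretic data.

Lusztig classified the characters for connected centre in \cite{L84}, and for
general $\G$ up to diagonal automorphisms in \cite{L88}. For $p\ge5$, Arote
and Mishra \cite{AM} refine the second result to a Jordan decomposition of
individual characters, which depends on a pinning and on a global
normalization. They distinguish the cuspidal members of a diagonal orbit by a
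rational unipotent class and by the action of its stabilizer on a
Gelfand--Graev multiplicity space, and they check type by type that these
invariants suffice. Their method was our starting point. The coordinates $y$
and $\sigma$ refine their two invariants (Proposition~\ref{prop:stabilizer}),
apply to all characters, and require no type-by-type verification.

The idea of separating characters by the stabilizer action is due to Kawanaka
\cite[2.4.5]{K87}. Shoji used it for special linear groups \cite{Sh06}, and
Brunat, Dudas and Taylor developed it for unipotent characters \cite{BDT}.
The model for our groupoid is the work of Losev and Ostrik \cite{LO} in
characteristic zero. They show that the category attached to a cell of a Weyl
group acts on modules over a finite $W$-algebra with pointed dual category;
see also \cite{DF}. Reeves \cite{Re} combines their result with categorical
traces to describe the unipotent representations of split groups. Lusztig and
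Yun \cite{LY} describe all series through categorical centres and endoscopic
groups. For the regular class, bi-Whittaker sheaves are studied in \cite{BD},
and the Bessel functions of generic principal series are related to
Kloosterman sheaves in \cite{CGZ}.

Our proof takes as input the results of Lusztig, Shoji and Taylor for
connected centre that are collected in Theorem~\ref{thm:families}. The
parameters live on $\G$ and not on its dual. We show that $\bar A_y$ has the
order predicted by Jordan decomposition (Proposition~\ref{prop:order}).
We do not compare the parameters with the maps of \cite{AM}, and we do not
treat Harish-Chandra induction.

\paragraph{From the mass formula to a single orbit.}
We define $\cS(d,d')$ by a condition that passes to subquotients, and show
that its trace functions span the Bessel functions of the family. The group
$A_d\times A_d$ acts on $\cS(d,d)$, and the fixed points of an element count
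the Bessel functions for a pair of rational forms of $d$. By Burnside's lemma
the number of orbits is $\sum_{\rho\in\cF_\bc}\ip{\overline\Gamma_{\cO_\bc}}{\rho}^2$.
The mass formula shows that this sum is one.

\paragraph{From a single orbit to a groupoid.}
The product $J^\rho(g)J^\rho(h)$ is a twisted average of $J^\rho(guh)$ over
$u\in\bU_d^F$. On sheaves this average is a comultiplication, and its counit
is the stalk at the identity. Transitivity forces the cohomological amplitudes
of these two functors to add. Their composite is the identity, so both are
exact up to a shift. The structure constants are therefore nonnegative
integers, and a second use of transitivity shows that they are those of a
groupoid.

\paragraph{Organization of the proof.}
Part~\ref{part:sheaves} constructs $\fB$. After the preliminaries,
Section~\ref{sec:bessel} defines the Bessel sheaves, Theorem~\ref{thm:transitive}
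proves transitivity, and Theorem~\ref{thm:groupoid} gives the groupoid.
Part~\ref{part:reps} passes to rational points. Theorem~\ref{thm:main} is
proved in Section~\ref{sec:rational}, and the last two sections treat
stabilizers and disconnected groups.

\part{Bessel sheaves}\label{part:sheaves}

\section{Notation and conventions}

Varieties are taken over $\overline\F_q$. Fix a prime $\ell\ne p$ and identify
$\Ql$ with $\C$. A \emph{constituent} of a complex $K\in D^b_c(X,\Ql)$ is a
simple subquotient of some $\pH^iK$. Let $\cD(X)$ be the full subcategory of
complexes whose constituents come from pure perverse sheaves over finite
fields. It is stable under all the operations used below \cite[\S5]{BBD}.
Simple perverse sheaves are considered up to isomorphism. We put $F(K)=F_*K$.
An isomorphism $F^*K\simeq K$ defines a trace function $\chi_K$ on $X^F$, and
by iteration a trace function on each $X^{F^m}$.

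\begin{lemma}[Trace functions]\label{lem:trace}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $\chi_K$ is a linear combination of the $\chi_b$, for $b$
an $F$-stable constituent of $K$. If such a $b$ occurs exactly once in
$\bigoplus_i\pH^iK$, its coefficient is nonzero.
\item Finitely many distinct $F$-stable simple perverse sheaves in $\cD(X)$
have linearly independent trace functions on $X^{F^m}$ for all large $m$.
\item A pure complex whose trace functions vanish for all sufficiently
divisible $m$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take composition series of the $\pH^iK$ with their Frobenius
structures. A cycle of length greater than one in the permutation of the
constituents contributes trace zero. Assertion (ii) follows from the
quasi-orthogonality of trace functions of simple pure perverse sheaves
\cite[\S7]{SFFK}. For (iii), the class of the complex in the Grothendieck
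group over some finite field is zero \cite[1.1.2]{La}. Its perverse cohomology
sheaves have distinct weights, so they cannot cancel.
\end{proof}

\begin{lemma}[Finitely many constituents on the fibres]\label{lem:fibres}
Let $\cS$ be a finite set of simple perverse sheaves on $X$, and let
$K\in\cD(X\times Y)$. Suppose that for every closed point $y$ the constituents
of $K_y=K|_{X\times\{y\}}$ lie in $\cS$. Then every constituent of $K$ has the
form $b\boxtimes Q$ with $b\in\cS$. In particular, the constituents of
$\pr_{X!}K$ lie in $\cS$.
\end{lemma}
\begin{proof}
An exterior product of simple perverse sheaves is simple. We must therefore
show that $K$ lies in the triangulated category generated by the complexes
$b\boxtimes Q$ with $b\in\cS$. By noetherian induction we may replace $Y$ by
a nonempty open subset, which we take smooth and connected of dimension $n$.
By generic base change \cite{De} we may assume the following for every
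constituent $P$ of $K$ and every $b\in\cS$: all the $P_y[-n]$ are perverse,
and
\[
 \pr_{Y*}R\mathcal Hom(b\boxtimes\Ql[n],P)
\]
has lisse cohomology and commutes with restriction to points. The first
condition implies that the constituents of $P_y$ are constituents of $K_y$.
Hence some $b\in\cS$ embeds in some $P_y[-n]$. For this $b$, the displayed
complex has no cohomology in negative degrees, and its cohomology $V$ in
degree zero is nonzero. Adjunction gives a nonzero map $b\boxtimes V[n]\to P$.
Thus $P$ is a constituent of $b\boxtimes V[n]$.
\end{proof}

Let $m$ be the multiplication of $\G$. Convolution is
$K*K'=m_!(K\boxtimes K')$, and $\delta_g$ is the skyscraper sheaf at $g$.
The same symbols are used for functions. For $\cF\subset\Irr(G)$, let $M(\cF)$
be the span of the matrix coefficients of the members of $\cF$. This is a
two-sided ideal for convolution, and its unit is the class function
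$z_\cF=|G|^{-1}\sum_{\rho\in\cF}\dim\rho\cdot\Tr\rho$.

\section{Whittaker data and families}\label{sec:data}

\subsection{Whittaker data and their transport}

We recall Kawanaka's construction; see \cite{K86}, \cite[\S\S2--5]{Ta} and
\cite[\S6]{BDT}. Let $\lambda$ be a cocharacter of the derived group of $\G$
that is conjugate to the one given by the weighted Dynkin diagram of a
unipotent class $\cO$. For $i\geq1$, let $\bU_i$ be generated by the root
subgroups of $\lambda$-weight at least $i$. The group $C_\G(\lambda)$ has a
dense orbit on the linear forms on $\bU_2/\bU_3$. Take $\phi$ in that orbit.
Then $\phi([u,v])$ is a symplectic form on $\bU_1/\bU_2$. The pairs
$(\lambda,\phi)$ belonging to $\cO$ form one $\G$-orbit. The stabilizer of a
pair is reductive, and its component group is that of the centralizer of an
element of $\cO$.

\begin{definition}
A \emph{Whittaker datum} for $\cO$ is a triple $d=(\lambda,\phi,L)$, where $L$
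is a Lagrangian subspace of $\bU_1/\bU_2$. We put $\cO_d=\cO$, write $\bC_d$
for the stabilizer of $(\lambda,\phi)$, and put $A_d=\bC_d/\bC_d^\circ$.
The group $\bU_d$ is the inverse image of $L$ in $\bU_1$, and
$\phi_d\colon\bU_d\to\mathbb G_a$ is the unique $\lambda(-1)$-invariant
homomorphism extending $\phi$.
\end{definition}

For $F$-stable $d$ put $\psi_d=\psi\circ\Tr_{\F_q/\F_p}\circ\,\phi_d$. The
character $\Gamma_d=\Ind_{\bU_d^F}^G\psi_d$ does not depend on $L$, and
$\ip{\Gamma_d}{\rho}=\dim W_d(\rho)$.

Let $\cL_\psi$ be the Artin--Schreier sheaf, and let $e_d$ be the extension by
zero of $\phi_d^*\cL_\psi[2\dim\bU_d](\dim\bU_d)$. Then $e_d*e_d\simeq e_d$.
We call $K$ \emph{left $d$-equivariant} if $e_d*K\simeq K$, and similarly on
the right. Since $\bU_d$ is connected and unipotent, equivariance passes to
constituents. For $F$-stable $d$ the trace function of $e_d$ is
$\psi_d/|\bU_d^F|$, which we again denote by $e_d$.

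Write $g\colon d'\to d$ if $g\in\G$ carries $(\lambda',\phi')$ to
$(\lambda,\phi)$. No condition is imposed on the Lagrangians. In this case put
\[
 t_g=e_d*\delta_g*e_{d'}[-r],\qquad r=\dim L/(L\cap gL').
\]

\begin{lemma}[Transport]\label{lem:transport}
For $h\colon d''\to d'$ and $g\colon d'\to d$ one has $t_g*t_h\simeq t_{gh}$.
Left convolution with $t_g$ is a $t$-exact equivalence from left
$d'$-equivariant to left $d$-equivariant complexes. Right convolution with
$t_g$ is a $t$-exact equivalence from right $d$-equivariant to right
$d'$-equivariant complexes. The same holds on $\G\times X$ for any variety $X$.
\end{lemma}
\begin{proof}
After translation we may assume that $g=h=1$, so that only the Lagrangian
changes. Then $t_1$ is the geometric intertwining kernel between two
Schr\"odinger models for the Heisenberg group $\bU_1/\ker\phi$. These kernels
compose as stated \cite{GH,LL}. Locally on the base of the $\bU_1$-torsor,
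convolution with $t_1$ is a partial Fourier--Deligne transform in $r$
variables, composed with twists by rank one local systems. It is $t$-exact by
\cite[1.3.2.3]{La}.
\end{proof}

We abbreviate $t_g*b$ to $gb$ and $b*t_g$ to $bg$. The source and target of
$g$ will be clear from the context.

Suppose that $d$ is $F$-stable, and put $A=A_d$. For $a\in A$ choose
$g_a\in\G$ such that $g_a^{-1}F(g_a)\in\bC_d$ represents $a$, and choose an
$F$-stable datum $d_a$ with $g_a\colon d\to d_a$. By Lang's theorem every
$F$-stable datum for $\cO$ is $G$-conjugate to some $d_a$, up to a change of
Lagrangian. Put
\begin{equation}\label{eq:average}
 \overline\Gamma_\cO=\frac1{|A|}\sum_{a\in A}\Gamma_{d_a}.
\end{equation}
This is also the sum of $\Gamma_{d'}/|A_{d'}^F|$ over the $G$-classes of
$F$-stable pairs $(\lambda',\phi')$ belonging to $\cO$. Hence it is
independent of $d$ and invariant under diagonal automorphisms.

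\subsection{Cells and the mass formula}

Fix an $F$-stable Borel subgroup $\bB$ and an $F$-stable maximal torus
$\mathbf T\subset\bB$. We call a complex \emph{left} or \emph{right
monodromic} if it is an object of the $(\bB,\cL)$-equivariant derived category
on that side, for a Kummer local system $\cL$ on $\mathbf T$. If $P$ is right
monodromic and $Q$ is left monodromic for the same $\cL$, then $P\boxtimes Q$
descends to $\G\times^\bB\G$. Its direct image in $\G$ is denoted $P\star Q$.
For different local systems put $P\star Q=0$. The multiplication map is
proper, so $\star$ preserves purity, and it sends simple perverse sheaves to
semisimple complexes. One has $K*(P\star Q)\simeq(K*P)\star Q$, and likewise
on the right.

The simple perverse sheaves that are monodromic on both sides are the
intersection complexes $\IC_x$, indexed by pairs $x=(w,\cL)$ with $w$ in the
Weyl group. Write $x'\le x$ if $\IC_{x'}$ is a constituent of some
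$\IC_{x_1}\star\IC_x\star\IC_{x_2}$. The equivalence classes of this preorder
are the \emph{cells}. When the two monodromies of $\IC_x$ agree, there is a
complex on $\G\times\G/\bB$ whose fibre over $h\bB$ is
$\delta_h*\IC_x*\delta_{h^{-1}}$. Its direct image $K_x$ in $\G$ is
semisimple. The constituents of the $K_x$ are the character sheaves.

\begin{theorem}[Families]\label{thm:families}
There is a map $\bc\mapsto\cO_\bc$ from cells to unipotent classes, compatible
with automorphisms of $\G$. For every Frobenius $F$ there is a partition of
$\Irr(G)$ into sets $\cF_\bc$, indexed by the $F$-stable cells, such that the
following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\bc'<\bc$, then $\dim\cO_{\bc'}<\dim\cO_\bc$.
\item If $\rho\in\cF_\bc$ and $W_d(\rho)\ne0$, then $\dim\cO_d\le\dim\cO_\bc$.
\item For $\rho\in\cF_\bc$ the number
$\mu(\rho)=\ip{\overline\Gamma_{\cO_\bc}}{\rho}$ is positive, and
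$\sum_{\rho\in\cF_\bc}\mu(\rho)^2=1$.
\item The idempotent $z_{\cF_\bc}$ is a linear combination of trace functions
of $F$-stable constituents of the complexes $K_x$ with $x\in\bc$.
\item Let $x\in\bc$. After replacing $F$ by any sufficiently divisible power,
$\chi_{\IC_x}$ lies in $\sum_{\bc'\le\bc}M(\cF_{\bc'})$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Connected centre.} Lusztig assigns a cell to each character sheaf
\cite[\S16]{L85}. A character sheaf with cell $\bc$ occurs in $K_x$ for some
$x\in\bc$, and every constituent of such a $K_x$ has cell at most $\bc$.
By Shoji's theorem \cite{Sh95}, the trace functions of the $F$-stable
character sheaves with cell $\bc$ span the same space as one of the families
of \cite{L84}. This family is $\cF_\bc$, and (iv) follows.

For (v), put $f=\chi_{\IC_x}$ and $f^*(g)=\overline{f(g^{-1})}$. Then $f*f^*$
is a combination of the $\chi_{\IC_{x'}}$ with $x'\le x$ and equal
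monodromies. Its average under conjugation is a combination of the
$\chi_{K_{x'}}$, so it is orthogonal to every $\rho$ outside the families in
question. The scalar product of this average with $\rho$ is a positive
multiple of the squared norm of the component of $f$ in $M(\rho)$. This proves (v).

The class $\cO_\bc$ is the common wave front set of the members of $\cF_\bc$
(\cite[Theorem~11.2]{L92}, \cite[Theorem~14.10]{Ta}), which gives (ii). It is
obtained from $\bc$ by truncated induction and the Springer correspondence.
Its dimension is $2(\dim\G/\bB-a(\bc))$, where $a$ is Lusztig's function.
Since $\bc'<\bc$ implies $a(\bc')>a(\bc)$, we obtain (i). The mass formula
(\cite[Theorem~11.2]{L92}, \cite[Proposition~15.4]{Ta}) states that
$\mu(\rho)=1/n_\rho$, where $n_\rho$ is the denominator of the generic degree.
By \cite[4.26]{L84}, the numbers $1/n_\rho$ are the absolute values of the
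entries in one column of the unitary Fourier matrix of the family. This gives (iii).

\emph{Arbitrary centre.} Choose a regular embedding $\G\subset\Gt$, and let
$X$ be the group of Kummer local systems on the torus $\Gt/\G$. Up to a shift,
the $\IC_x$ on $\G$ are the restrictions of those on $\Gt$. Two restrictions
agree exactly when the sheaves differ by a twist in $X$. Twisting does not
change the class of a cell. By (i) for $\Gt$, the cells of $\G$ are therefore
the $X$-orbits of cells of $\Gt$. We give such an orbit $\bc$ the class of its
members, and (i) follows.

Let $\bc$ be $F$-stable. It is a torsor under $X/\Omega$, where $\Omega$ is
the finite stabilizer of any of its members. The map $F-1$ is surjective on
$X$, and its kernel is the character group of $\widetilde G/G$. By the snake
lemma, $F-1$ is surjective on $X/\Omega$ with a kernel of the same order.
So $\bc$ has exactly $[\widetilde G:G]$ members $\tilde\bc$ that are
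$F$-stable. Let $\cF_\bc$ consist of the constituents of the restrictions of
the characters in the corresponding families $\cF_{\tilde\bc}$. Clifford
theory shows that this defines a partition, and that $z_{\cF_\bc}$ is the
restriction of $\sum_{\tilde\bc}z_{\cF_{\tilde\bc}}$. The two groups have the
same Whittaker data, so (ii), (iv) and (v) follow by restriction.

The component group $A_d$ for $\G$ surjects onto the one for $\Gt$. Hence
$\Ind_G^{\widetilde G}\overline\Gamma_{\cO_\bc}$ is the average
\eqref{eq:average} for $\widetilde G$. Put
$\gamma=\sum_{\rho\in\cF_\bc}\mu(\rho)\Tr\rho$. It is
$\widetilde G$-invariant. Reciprocity now gives $\mu(\rho)>0$, and also
\[
 [\widetilde G:G]\,\ip\gamma\gamma=\ip{\Ind\gamma}{\Ind\gamma}
 =\sum_{\tilde\bc}\ \sum_{\tilde\rho\in\cF_{\tilde\bc}}\mu(\tilde\rho)^2
 =[\widetilde G:G].
\]
This proves (iii).
\end{proof}

\section{The Bessel sheaves of a cell}\label{sec:bessel}

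We obtain sheaves on $\G$ by convolving over $\bB$, as Grojnowski did for
double cosets of symmetric subgroups \cite{Gr}.

\begin{definition}
A simple perverse sheaf is \emph{$\bc$-small} if it is a constituent of
$P\star\IC_x\star Q$ for some $x\le\bc$, some right monodromic $P\in\cD(\G)$
and some left monodromic $Q\in\cD(\G)$. Let $\cI_\bc$ be the category of
complexes all of whose constituents are $\bc$-small. For Whittaker data $d,d'$
for $\cO_\bc$, let $\cS(d,d')$ be the set of $\bc$-small simple perverse
sheaves that are left $d$-equivariant and right $d'$-equivariant. These are
the \emph{Bessel sheaves} of $\bc$.
\end{definition}

By d\'evissage we may take $P$ and $Q$ simple. Then $P\star\IC_x\star Q$ is
semisimple. Thus every $\bc$-small sheaf is a \emph{direct summand} of a
complex of this form. It follows that $\cI_\bc$ is a two-sided ideal for $*$.
In particular it does not depend on the choice of $\bB$.

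\begin{lemma}[Vanishing on larger classes]\label{lem:vanishing}
If $\dim\cO_d>\dim\cO_\bc$, then $e_d*K=0$ and $K*e_d=0$ for all $K\in\cI_\bc$.
\end{lemma}
\begin{proof}
By symmetry it suffices to show that $(e_d*P)\star\IC_x=0$ for $x\le\bc$.
Passing to the constituents of $e_d*P$, we must show that $P\star\IC_x=0$ when
$P$ is simple and left $d$-equivariant. This complex is pure. Replace $F$ by
any sufficiently divisible power. The trace function of $P\star\IC_x$ is then
a multiple of $e_d*\chi_P*\chi_{\IC_x}$. It vanishes by
Theorem~\ref{thm:families}(i), (ii) and (v). Apply Lemma~\ref{lem:trace}(iii).
\end{proof}

From now on the cell $\bc$ is fixed, and Whittaker data belong to $\cO_\bc$
unless another class is named. If $\bc,d,d'$ are $F$-stable, put
$\cB(d,d')=e_d*M(\cF_\bc)*e_{d'}$. This is the span of the matrix entries of
the $J^\rho_{d,d'}$ with $\rho\in\cF_\bc$, so
\begin{equation}\label{eq:dimension}
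 \dim\cB(d,d')=\sum_{\rho\in\cF_\bc}\dim W_d(\rho)\,\dim W_{d'}(\rho).
\end{equation}

\begin{proposition}[The trace functions lie in the family]\label{prop:member}
If $\bc,d,d'$ and $b\in\cS(d,d')$ are $F$-stable, then $\chi_b\in\cB(d,d')$.
\end{proposition}
\begin{proof}
Equivariance gives $\chi_b=e_d*\chi_b*e_{d'}$. Let $\bc'\ne\bc$ be an
$F$-stable cell. We must show that $\chi_b$ has no component in $M(\cF_{\bc'})$.

Suppose first that $\bc'>\bc$, and let $\rho\in\cF_{\bc'}$. Since
$\mu(\rho)>0$, there is an $F$-stable datum $d''$ for $\cO_{\bc'}$ with
$W_{d''}(\rho)\ne0$. Lemma~\ref{lem:vanishing} gives
$e_{d''}*\delta_g*\chi_b=0$ for all $g\in G$. The algebra $M(\rho)$ is simple,
and $e_{d''}$ has a nonzero component in it. So the component of $\chi_b$ is zero.

In the remaining case, every cell lying below both $\bc$ and $\bc'$ is
strictly below $\bc$. Let $b$ be a summand of $P\star\IC_x\star Q$ with
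$x\le\bc$. For $x'\in\bc'$ and $h\in\G$, the complex
$N=\IC_{x'}*\,\delta_{h^{-1}}*b$ is a summand of
\[
 \IC_{x'}\star H\star\IC_x\star Q.
\]
Here $H$ is obtained by averaging $\delta_{h^{-1}}*P$ over $\bB$ on the left,
and it is monodromic on both sides. Each constituent of $N$ is therefore
$\bc''$-small for some $\bc''<\bc$. Lemma~\ref{lem:vanishing} gives
$N*e_{d'}=0$. But $N*e_{d'}\simeq N$, so $N=0$. As $h$ is arbitrary, proper
base change yields $K_{x'}*b=0$ whenever $K_{x'}$ is defined. The constituents
of $K_{x'}$ are direct summands up to shift, so they also annihilate $b$.
By Theorem~\ref{thm:families}(iv), $z_{\cF_{\bc'}}*\chi_b=0$.
\end{proof}

\begin{proposition}[Finiteness and spanning]\label{prop:span}
The set $\cS(d,d')$ is finite. If $\bc,d,d'$ are $F$-stable, the functions
$\chi_b$ with $b\in\cS(d,d')^F$ span $\cB(d,d')$.
\end{proposition}
\begin{proof}
For $F$-stable data, $\dim W_d(\rho)\le|A_d|\mu(\rho)$. Hence
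$\dim\cB(d,d')\le|A_d|^2$ by \eqref{eq:dimension} and
Theorem~\ref{thm:families}(iii). This bound holds for every power of $F$.
Apply Proposition~\ref{prop:member} and Lemma~\ref{lem:trace}(ii) to a finite
subset of $\cS(d,d')$ and a suitable power of $F$. We find that
$|\cS(d,d')|\le|A_d|^2$.

The space $\cB(d,d')$ is spanned by the functions
$e_d*\delta_g*z_{\cF_\bc}*e_{d'}$ with $g\in G$. By
Theorem~\ref{thm:families}(iv) and Lemma~\ref{lem:trace}(i), it suffices to
show that the constituents of $e_d*\delta_g*K_x*e_{d'}$ lie in $\cS(d,d')$
for $x\in\bc$. This complex is the direct image of a complex on
$\G\times\G/\bB$ with fibres
\[
 e_d*\delta_{gh}*\IC_x*\,\delta_{h^{-1}}*e_{d'}.
\]
The fibres belong to $\cI_\bc$ and are equivariant on both sides. Their
constituents thus lie in the finite set $\cS(d,d')$, and
Lemma~\ref{lem:fibres} applies.
\end{proof}

\section{Transitivity from the mass formula}

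By Lemma~\ref{lem:transport}, transport gives bijections between the sets
$\cS(d,d')$. In particular $\bC_d$ acts on $\cS(d,d)$ on the left and on the
right. The group $\bC_d^\circ$ is generated by tori, which are divisible.
It therefore acts trivially on this finite set, and we obtain an action of
$A_d\times A_d$.

\begin{theorem}[A single orbit]\label{thm:transitive}
The set $\cS(d,d)$ is a single orbit of $A_d\times A_d$. If $\bc,d,d'$ are
$F$-stable, the functions $\chi_b$ with $b\in\cS(d,d')^F$ form a basis of
$\cB(d,d')$.
\end{theorem}
\begin{proof}
Let $\bc$ and $d$ be $F$-stable, and put $A=A_d$. The bijection
$b\mapsto g_abg_{a'}^{-1}$ from $\cS(d,d)$ to $\cS(d_a,d_{a'})$ carries the
permutation $b\mapsto aF(b)a'^{-1}$ to $F$. Proposition~\ref{prop:span} gives
\begin{equation}\label{eq:inequality}
 \dim\cB(d_a,d_{a'})\le|\cS(d_a,d_{a'})^F|
 =\#\{b\in\cS(d,d):aF(b)a'^{-1}=b\}.
\end{equation}
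Average over $(a,a')\in A\times A$. By \eqref{eq:dimension} the left side has
average $\sum_\rho\mu(\rho)^2=1$. The average of the right side is the number
of $F$-stable $(A\times A)$-orbits in $\cS(d,d)$.

To prove transitivity, we may replace $F$ by a power that fixes $\bc$, $d$,
and every element of $A$ and of $\cS(d,d)$. If $m\equiv1\pmod{|A|}$, the same
elements $g_a$ and data $d_a$ serve for $F^m$. For large such $m$,
Lemma~\ref{lem:trace}(ii) and Proposition~\ref{prop:member} make
\eqref{eq:inequality} an equality for $F^m$ and all $(a,a')$. So there is
exactly one orbit.

Return to the original $F$. Both averages are now equal to one, and hence
\eqref{eq:inequality} is an equality for every $(a,a')$. Neither
$\dim\cB(d,d')$ nor $|\cS(d,d')^F|$ changes when one of the data is conjugated
by $G$ or has its $F$-stable Lagrangian changed. The spanning set of
Proposition~\ref{prop:span} is therefore a basis in all cases.
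\end{proof}

\section{Exactness and the groupoid}\label{sec:groupoid}

\subsection{The comultiplication}

For $K,Q\in\cD(\G)$, a change of variables on $\G\times\G$ gives
$m^*K*(Q\boxtimes\delta_1)\simeq(\delta_1\boxtimes Q)*m^*K$. Define
\[
 \Delta_dK=m^*K*(e_d\boxtimes\delta_1)\simeq(\delta_1\boxtimes e_d)*m^*K.
\]
The corresponding operation on functions is
$\Delta_df(g,h)=\sum_ue_d(u)f(gu^{-1}h)$. By proper base change,
\begin{equation}\label{eq:restrict}
 \Delta_dK|_{\{g\}\times\G}\simeq e_d*\delta_{g^{-1}}*K,\qquad
 \Delta_dK|_{\G\times\{h\}}\simeq K*\delta_{h^{-1}}*e_d.
\end{equation}
The definition also gives
\begin{align}
 \Delta_d(Q*K*Q')&\simeq(Q\boxtimes\delta_1)*\Delta_dK*(\delta_1\boxtimes Q'),
 \label{eq:outer}\\
 \Delta_dK*(t_g\boxtimes\delta_1)&\simeq(\delta_1\boxtimes t_g)*\Delta_{d'}K
 \qquad(g\colon d'\to d),\label{eq:inner}\\
 (\Delta_d\boxtimes1)\Delta_{d'}K&\simeq(1\boxtimes\Delta_{d'})\Delta_dK.
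 \label{eq:coassociative}
\end{align}
Let $b\in\cS(d,d'')$. Apply Lemma~\ref{lem:fibres} to $\Delta_{d'}b$ in each
variable, using \eqref{eq:restrict}. It shows that every constituent of
$\Delta_{d'}b$ has the form $b'\boxtimes b''$, with $b'\in\cS(d,d')$ and
$b''\in\cS(d',d'')$.

\begin{theorem}[Exactness]\label{thm:exact}
There is an integer $k$ with the following two properties. For all $d,d',d''$
and $b\in\cS(d,d'')$, the complex $\Delta_{d'}b[k]$ is perverse. For all
$b\in\cS(d,d)$, the stalk $b_1$ at the identity is concentrated in degree $-k$.
\end{theorem}
\begin{proof}
By \eqref{eq:outer}, \eqref{eq:inner} and Lemma~\ref{lem:transport}, the first
assertion for a single triple $d=d'=d''$ implies it for all triples, with the
same $k$. It therefore suffices to fix one datum $d$. Put
\[
 X=\bigoplus_{b\in\cS(d,d)}\Delta_db,\qquad
 \iota\colon\G\to\G\times\G,\quad\iota(h)=(1,h).
\]
By \eqref{eq:restrict}, $\iota^*X=\bigoplus b$ is perverse and nonzero. Since
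$\iota^*(b'\boxtimes b'')=b'_1\otimes b''$, some stalk $b'_1$ is nonzero. Let
$i\le j$ be the least and greatest degrees occurring in the stalks $b'_1$ for
$b'\in\cS(d,d)$. Let $k\le l$ be the least and greatest perverse degrees of $X$.

Consider the perverse sheaves whose constituents have the form
$b'\boxtimes b''$ with $b',b''\in\cS(d,d)$. The functor $\iota^*$ sends them to
complexes with perverse degrees in $[i,j]$. Hence on these sheaves
$\pH^j\iota^*$ is right exact and $\pH^i\iota^*$ is left exact, and
\begin{equation}\label{eq:corners}
 \pH^{l+j}(\iota^*X)=\pH^j\iota^*(\pH^lX),\qquad
 \pH^{k+i}(\iota^*X)=\pH^i\iota^*(\pH^kX).
\end{equation}

Let $b'\boxtimes b''$ be a simple quotient of $\pH^lX$, and let $c,c'\in\bC_d$.
Convolve on the left with $t_c$ and on the right with $t_{c'}$ in the first
variable, and on the left with $t_{c'^{-1}}$ in the second variable. This is a
$t$-exact equivalence. By \eqref{eq:outer} and \eqref{eq:inner} it preserves
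the isomorphism class of $X$. So $cb'c'\boxtimes c'^{-1}b''$ is also a
quotient of $\pH^lX$. By Theorem~\ref{thm:transitive} we may therefore assume
that $H^j(b'_1)\ne0$. Right exactness and \eqref{eq:corners} give
$\pH^{l+j}(\iota^*X)\ne0$, whence $l+j=0$.

The same argument with a simple subobject of $\pH^kX$ gives $k+i=0$. Thus
$(l-k)+(j-i)=0$. Both terms are nonnegative, so $l=k$ and $i=j=-k$.
\end{proof}

\subsection{The multiplication table}

For $b'\in\cS(d,d')$ and $b''\in\cS(d',d'')$ define
\[
 [b'][b'']=\sum_{b\in\cS(d,d'')}n^b_{b',b''}\,[b],
\]
where $n^b_{b',b''}\geq0$ is the multiplicity of $b'\boxtimes b''$ in the
perverse sheaf $\Delta_{d'}b[k]$. The product is associative by
\eqref{eq:coassociative} and Theorem~\ref{thm:exact}. By \eqref{eq:restrict}
the elements
\[
 1_d=\sum_{b\in\cS(d,d)}\dim H^{-k}(b_1)\,[b]
\]
are left and right units. Put $Y_d=\{b\in\cS(d,d):b_1\ne0\}$.

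\begin{theorem}[The Bessel groupoid]\label{thm:groupoid}
The sets $\cS(d,d')$ form the morphisms of a connected groupoid $\fB$ with
object set $\coprod_dY_d$. One has $[b'][b'']=[b'b'']$ if $b',b''$ are
composable, and $[b'][b'']=0$ otherwise. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $y\in Y_d$ the stalk $y_1$ has dimension one.
\item For $g\colon d'\to d$ and $y\in Y_{d'}$, the sheaf $g\cdot y=gyg^{-1}$
lies in $Y_d$, and $gy$ is a morphism from $y$ to $g\cdot y$. Every morphism
has this form.
\item The group $A_d$ is transitive on $Y_d$. If $\bC_y$ is the stabilizer of
$y$ in $\bC_d$, then $c\mapsto cy$ is a homomorphism from $\bC_y$ onto
$\bar A_y$. Its kernel $\bN_y$ contains $\bC_d^\circ$.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with the usual argument for the unit of a ring with a positive basis.
Let $y\in Y_d$. In the equation $[y]1_d=[y]$ all coefficients are nonnegative
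integers. Hence exactly one $y'\in Y_d$ has $[y][y']\ne0$. For this element,
$[y][y']=[y]$ and $\dim y'_1=1$. The equation $1_d[y']=[y']$ shows in the same
way that $[y][y']=[y']$. So $y'=y$. This proves (i), and it shows that the
$[y]$ are orthogonal idempotents with sum $1_d$.

Extend transport linearly. Equations \eqref{eq:outer} and \eqref{eq:inner} give
\[
 [gb'][b'']=g([b'][b'']),\qquad[b'g][b'']=[b'][gb''].
\]
For $g\colon d'\to d$ put $\theta_g=g1_{d'}$. Then $[gb]=\theta_g[b]$ and
$[bg]=[b]\theta_g$. Lemma~\ref{lem:transport} gives
$\theta_g\theta_h=\theta_{gh}$, and in particular
$\theta_g\theta_{g^{-1}}=1_d$. Consequently
$\sum_{y\in Y_{d'}}[gyg^{-1}]=1_d$, so that $g\cdot y\in Y_d$.

Fix an object $y_0$. By Theorem~\ref{thm:transitive} every Bessel sheaf has
the form $hy_0h'=(hh')(h'^{-1}\cdot y_0)$. It is thus of the form $gy$ for an
object $y$. For two such sheaves,
\[
 [gy][hy']=\theta_{gh}[h^{-1}\cdot y][y']=
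 \begin{cases}[ghy']&\text{if }h\cdot y'=y,\\0&\text{otherwise.}\end{cases}
\]
In particular, $y$ and $g\cdot y$ are determined by the sheaf $gy$: they are
the objects whose idempotents fix $[gy]$ on the right and on the left. The
displayed formula is then the composition law of a groupoid, in which $gy$ has
inverse $g^{-1}(g\cdot y)$. This proves (ii). If an object is written as
$hy_0h'$, it equals its own source $h'^{-1}\cdot y_0$. This gives
connectedness and the transitivity in (iii). The rest of (iii) follows from
the composition law.
\end{proof}

\part{Irreducible representations}\label{part:reps}

\section{Rational points and the classification}\label{sec:rational}

Let $\bc$ be $F$-stable. Then $F$ acts on $\fB$ by transport of structure.
For each $F$-stable morphism $b$ fix a trace function $\chi_b$. By
Theorem~\ref{thm:groupoid}(i) we may assume that $\chi_y(1)=1$ for every
$F$-stable object $y$. If $b\in\cS(d,d)^F$ is not an object, then $\chi_b(1)=0$.

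\begin{proposition}[Product formula]\label{prop:product}
There are nonzero scalars $\kappa(b',b'')$, indexed by the composable pairs of
$\fB^F$, such that for $F$-stable $d,d',d''$ and $b\in\cS(d,d'')^F$,
\[
 \frac1{|\bU_{d'}^F|}\sum_{u\in\bU_{d'}^F}\psi_{d'}(u)^{-1}\chi_b(guh)
 =\sum_{b'b''=b}\kappa(b',b'')\,\chi_{b'}(g)\chi_{b''}(h).
\]
The sum on the right is over $b'\in\cS(d,d')^F$ and $b''\in\cS(d',d'')^F$.
\end{proposition}
\begin{proof}
The left side is the trace function of $\Delta_{d'}b$. By
Theorems~\ref{thm:exact} and~\ref{thm:groupoid}, the constituents of this
complex are the $b'\boxtimes b''$ with $b'b''=b$, and each occurs once.
Apply Lemma~\ref{lem:trace}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The groupoid was constructed in Theorem~\ref{thm:groupoid}. There are finitely
many $F$-stable data for $\cO_\bc$. Summing over them, put
\[
 W(\rho)=\bigoplus_dW_d(\rho),\qquad
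 \mathfrak A=\bigoplus_{\rho\in\cF_\bc}\End W(\rho).
\]
Since $\mu(\rho)>0$, each $W(\rho)$ is nonzero. So the $W(\rho)$ are exactly
the simple $\mathfrak A$-modules.

\emph{The expansion.} Regard $J_{d,d'}=(J^\rho_{d,d'})_\rho$ as a function
with values in the subspace $\bigoplus_\rho\Hom(W_{d'}(\rho),W_d(\rho))$ of
$\mathfrak A$. Composition with $J_{d,d'}$ identifies the dual of this
subspace with $\cB(d,d')$. By Theorem~\ref{thm:transitive} the subspace has a
basis $(x_b)$ dual to $(\chi_b)$, and
\[
 J_{d,d'}(g)=\sum_{b\in\cS(d,d')^F}\chi_b(g)\,x_b.
\]
Let $\rho_b$ be the $\rho$-component of $x_b$. It is unique because the
$\chi_b$ are independent. The formula for the projector $\pi_{d'}$ gives
\[
 J_{d,d'}(g)J_{d',d''}(h)=
 \frac1{|\bU_{d'}^F|}\sum_u\psi_{d'}(u)^{-1}J_{d,d''}(guh).
\]
Compare the coefficients of $\chi_{b'}(g)\chi_{b''}(h)$, using
Proposition~\ref{prop:product}. We obtain
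$x_{b'}x_{b''}=\kappa(b',b'')x_{b'b''}$ for composable pairs, and
$x_{b'}x_{b''}=0$ otherwise. Associativity shows that $\kappa$ is a cocycle.
This proves (a), and it identifies $\mathfrak A$ with the $\kappa$-twisted
algebra of the finite groupoid $\fB^F$.

\emph{The bijection.} We have $\sum_{y\in Y_d^F}x_y=J_{d,d}(1)$, so the $x_y$
are orthogonal idempotents. Put $W_y(\rho)=x_yW(\rho)$. Then
\begin{equation}\label{eq:decomposition}
 W_d(\rho)=\bigoplus_{y\in Y_d^F}W_y(\rho).
\end{equation}
The algebra $\mathfrak A$ is a product, over the isomorphism classes of
objects $y$ of $\fB^F$, of matrix algebras over the twisted group algebras
$x_y\mathfrak Ax_y=\C_\kappa[\bar A_y^F]$. Thus $W_y(\rho)\ne0$ for exactly one
isomorphism class of $y$. Putting $\sigma=W_y(\rho)$ gives the bijection in (b).

Fix an $F$-stable object $y_0$. For an $F$-stable object $y$, choose a morphism
$b\colon y_0\to y$ in $\fB$. The class of $b^{-1}F(b)$ in
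$H^1(F,\bar A_{y_0})$ determines $y$ up to isomorphism in $\fB^F$, and
depends only on that isomorphism class. Every class occurs. Indeed, for
$c\in\bC_{y_0}$ solve $g^{-1}F(g)=c$, choose an $F$-stable Lagrangian for the
target of $g$, and take $b=gy_0$. This completes (b).

\emph{The formulas.} The first formula in (c) follows from
\eqref{eq:decomposition}. For the second, let $y\in Y_d^F$. The morphisms in
$\cS(d,d)$ with source $y$ form one $F$-stable orbit under left transport by
$A_d$. As in \eqref{eq:inequality}, the number of elements of $\cS(d_a,d)^F$
with source $y$ therefore has average one as $a$ runs over $A_d$. That number
is $|\bar A_y^F|$ times the number of objects in $Y_{d_a}^F$ isomorphic to $y$.
Averaging the first formula gives $\mu(\rho)=\dim\sigma/|\bar A_y^F|$.

For the character formula, let $\pi_y=\rho_y\pi_d$, an idempotent of rank
$\dim\sigma$ on the space of $\rho$. By (a),
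\[
 \Tr(\pi_y\rho(g))=\sum_{b\in\bar A_y^F}\Tr\sigma(b)\,\chi_b(g).
\]
Now average over conjugates of $g$ and use Schur's lemma.

\emph{Equivariance.} An endomorphism $\alpha$ as in (d) is a universal
homeomorphism, and $\alpha_*$ commutes with convolution. It permutes the Borel
subgroups and the ideals $\cI_\bc$. It also permutes the complexes $e_d$,
because $\cL_\psi$ is defined over $\F_p$. The groupoids and the Bessel
functions are defined in terms of these objects alone, so (d) follows by
transport of structure.
\end{proof}

\section{The stabilizer action and the order of the automorphism group}

Let $d$ be $F$-stable. The representation
$\eta=\Ind_{\bU_d^F}^{\bU_1^F}\psi_d$ is irreducible, and the Weil
representation extends it to $\bC_d^F\bU_1^F$. Fix such an extension. Then
$\bC_d^F$ acts on $W_d(\rho)=\Hom_{\bU_1^F}(\eta,\rho)$. This is the action
considered in \cite{K87,BDT,AM}.

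\begin{proposition}[The multiplicity space as a stabilizer module]
\label{prop:stabilizer}
For $\rho\in\cF_\bc$ one has
\[
 W_d(\rho)\simeq\bigoplus_{y\in Y_d^F/\bC_d^F}
 \Ind_{\bC_y^F}^{\bC_d^F}W_y(\rho).
\]
An element $c\in\bC_y^F$ acts on $W_y(\rho)$ as $\rho_{cy}$ times a nonzero
scalar independent of $\rho$. If $\bC_y^F\to\bar A_y^F$ is surjective, then the
nonzero $\bC_y^F$-modules $W_y(\rho)$ with $\rho\in\cF_\bc$ are irreducible
and pairwise nonisomorphic.
\end{proposition}
\begin{proof}
We may assume that $Y_d^F$ is nonempty. Let $c\in\bC_d^F$ and $b\in\cS(d,d)$.
By \eqref{eq:restrict}, the stalk of $b$ at $c$ is the stalk of $c^{-1}b$ at
the identity, up to a shift. It has dimension one if $b=cy$ for some
$y\in Y_d$, and it is zero otherwise. Hence
\[
 J_{d,d}(c)=\sum_{y\in Y_d^F}\chi_{cy}(c)\,x_{cy},
\]
with all coefficients nonzero. On the other hand, the $\eta$-isotypic part of
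$\rho$ is $\eta\otimes W_d(\rho)$, and $\pi_d$ acts on it as a rank one
projector in the first factor. So $J^\rho_{d,d}(c)$ is the action of $c$ on
$W_d(\rho)$ multiplied by a matrix coefficient of the extension of $\eta$.
This scalar does not depend on $\rho$, and it is nonzero by the displayed
formula. Thus $c$ maps $W_y(\rho)$ to $W_{c\cdot y}(\rho)$ by a nonzero
multiple of $\rho_{cy}$. This proves the first two assertions. Under the
surjectivity hypothesis the image of $\bC_y^F$ spans $\C_\kappa[\bar A_y^F]$,
and the last assertion follows from Theorem~\ref{thm:main}(b).
\end{proof}

The surjectivity hypothesis holds whenever $F$ acts trivially on $A_d$. In
general the obstruction to lifting an element of $\bar A_y^F$ lies in
$H^1(F,\bN_y)$. Theorem~\ref{thm:main} supplies an operator for that element
whether or not it lifts.

To compare with Jordan decomposition, keep the notation $\Gt$, $\tilde\bc$
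and $\Omega$ from the proof of Theorem~\ref{thm:families}. Let $\mathcal G$ be
the finite group that Lusztig attaches to $\tilde\bc$ in \cite[Chapter~4]{L84}.
In terms of the dual group, $\Omega$ is the stabilizer of the corresponding
family in the component group of $C_{\G^*}(s)$.

\begin{proposition}[Order of the automorphism group]\label{prop:order}
For every object $y$ one has $|\bar A_y|=|\mathcal G|\,|\Omega|$.
\end{proposition}
\begin{proof}
Replace $F$ by a split power that fixes $y$, every element of $\bar A_y$,
every element of $\Omega$ and every element of $\tilde\bc$. Up to the constant
sign $(-1)^k$, each value of $\kappa$ on $\bar A_y$ is the Frobenius eigenvalue
on a one-dimensional multiplicity space. Passing to $F^m$ therefore raises the
class of $\kappa$ in $H^2(\bar A_y,\C^\times)$ to the $m$th power, and we may
assume that this class is trivial. By Theorem~\ref{thm:main}(b) and (c), the
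maximum of $1/\mu(\rho)$ on $\cF_\bc$ is then $|\bar A_y|$.

Let $\tilde\rho\in\Irr(\widetilde G)$ lie over $\rho\in\cF_\bc$. Its
restriction to $G$ is multiplicity free \cite{L88}. So the number $r$ of
constituents is the order of the stabilizer of $\tilde\rho$ in the character
group of $\widetilde G/G$, which is a subgroup of $\Omega$. Reciprocity gives
$\mu(\tilde\rho)=r\mu(\rho)$. Since $n_{\tilde\rho}$ divides $|\mathcal G|$,
\[
 1/\mu(\rho)=r\,n_{\tilde\rho}\le|\Omega|\,|\mathcal G|.
\]
The principal series character in $\cF_{\tilde\bc}$ attached to the special
representation is fixed by $\Omega$ and has $n_{\tilde\rho}=|\mathcal G|$.
Equality holds for it.
\end{proof}

\section{Disconnected groups}

Let $\bE$ be a linear algebraic group over $\F_q$ with identity component
$\G$. No condition is imposed on $\bE/\G$. The group $\bE$ acts on the cells
and on the Whittaker data of $\G$. Let $\bc$ be an $F$-stable cell. By
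Clifford theory, induction from the stabilizer of $\bc$ in $\bE^F$ is a
bijection on the irreducible representations lying over $\cF_\bc$. We may
therefore assume that $\bE$ stabilizes $\bc$.

Define $t_g\in\cD(\bE)$ for $g\in\bE$ by the same formula as before. For an
object $y\in Y_d$ with $d=(\lambda,\phi,L)$, let $\bE_y$ be the group of
elements of $\bE$ that fix $(\lambda,\phi)$ and satisfy $gyg^{-1}=y$.

\begin{theorem}[Classification for disconnected groups]\label{thm:disconnected}
The sheaves $gy$, for $g\in\bE$ and $y$ an object of $\fB$, form a connected
groupoid $\fB_\bE$ with the same objects as $\fB$. The automorphism group of
$y$ is $\bE_y/\bN_y$, an extension of $\bE/\G$ by $\bar A_y$. Assertions
\textup{(a)} and \textup{(b)} of Theorem~\ref{thm:main} hold for $\fB_\bE$ and
the irreducible representations of $\bE^F$ lying over $\cF_\bc$. In particular,
these representations correspond canonically to the pairs $(y,\sigma)$, with
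$y$ an isomorphism class of objects of $\fB_\bE^F$ and
$\sigma\in\Irr_\kappa\bigl((\bE_y/\bN_y)^F\bigr)$.
\end{theorem}
\begin{proof}
Conjugation by $\bE$ preserves $\cI_\bc$. Hence the translates of $\cI_\bc$
generate a two-sided ideal of $\cD(\bE)$. Let $\cS_\bE(d,d')$ be the set of
simple perverse sheaves in this ideal that are left $d$-equivariant and right
$d'$-equivariant. Those supported on a component $g\G$ are the $\delta_g*b$
with $b\in\cS(g^{-1}d,d')$. So $\cS_\bE(d,d')$ is finite.

The group $\bE$ preserves $\cO_\bc$, and $\G$ is transitive on the pairs
$(\lambda,\phi)$ belonging to this class. The stabilizer of $(\lambda,\phi)$
in $\bE$ therefore meets every component. By Theorem~\ref{thm:transitive}, its
two-sided action on $\cS_\bE(d,d)$ is transitive. Section~\ref{sec:groupoid}
used only the ideal property, finiteness, transitivity and
Lemma~\ref{lem:transport}. It thus applies to $\bE$ and produces $\fB_\bE$.
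A sheaf with nonzero stalk at the identity is supported on $\G$, so the
objects are unchanged. If $cy=y$, then $c\in\G$ for the same reason, so the
kernel $\bN_y$ is unchanged. Since $\bC_d$ is transitive on $Y_d$, the group
$\bE_y$ meets every component of $\bE$.

The matrix coefficients of the irreducible representations lying over
$\cF_\bc$ span $\bigoplus_g\delta_g*M(\cF_\bc)$, where $g$ runs over
$\bE^F/G$. Convolving with $e_d$ on the left and $e_{d'}$ on the right gives
$\bigoplus_g\delta_g*\cB(g^{-1}d,d')$. Every $F$-stable component of $\bE$ has
a rational point. By Theorem~\ref{thm:transitive}, the trace functions of
$\cS_\bE(d,d')^F$ therefore form a basis of this space. Finally, every
representation lying over $\cF_\bc$ has $W_d\ne0$ for some $F$-stable $d$.
The proof of (a) and (b) in Section~\ref{sec:rational} now applies without change.
\end{proof}

\end{document}
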